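\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{On the Wolff Maximal Function in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Wolff's circular maximal theorem to nondegenerate curves in $\RR^n$, with the sharp exponent $2n-1$. This follows from a variable coefficient theorem for families of curves with any number of parameters. That theorem also contains Zahl's estimates for cinematic families in the plane, and it gives sharp bounds for curve averages relative to fractal measures, one case of which is the helical maximal theorem. The proof reduces the problem to incidences between points and lines in the plane, by means of a minimum principle for the entropy of anisotropic boxes.
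\end{abstract}
\maketitle

\section{Introduction}
Let $n\geq2$, and let $\gamma\colon[0,1]\to\RR^n$ be a smooth curve that is \emph{nondegenerate}, meaning that $\det(\gamma',\dots,\gamma^{(n)})$ never vanishes. Write $v=(v',v'')\in\RR^2\times\RR^{n-2}$, let $\gamma^\delta(v,t)$ be the $\delta$--neighborhood of $v+t\gamma$, and define
\begin{equation}\label{defM}
M^\delta\phi(v'',t)=\sup_{v'\in\RR^2}\frac1{|\gamma^\delta(v,t)|}\int_{\gamma^\delta(v,t)}|\phi|.
\end{equation}
The supremum runs over two parameters. This is the largest number for which the remaining curves can fill out a set of dimension $n$. We ask for which $p$ the estimate
\begin{equation}\label{wolffBound}
\norm{M^\delta\phi}_{L^p(\RR^{n-2}\times[1,2])}\leq C_\eps\delta^{-\eps}\norm{\phi}_{L^p(\RR^n)}
\end{equation}
holds for every $\eps>0$. A box of dimensions $\rho\times\rho^2\times\dots\times\rho^n$ shows that $p\geq2n-1$ is necessary.

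When $\gamma$ is a circle, \eqref{defM} is Wolff's circular maximal function, and the case $p=3$ of \eqref{wolffBound} is Wolff's theorem \cite{Wolff}. Following work of Kolasa and Wolff \cite{KW}, Zahl \cite{Zahl1} extended this theorem to all smooth families of plane curves with cinematic curvature. Pramanik, Yang and Zahl \cite{PYZ} weakened the smoothness assumption. Zahl \cite{Zahl2} then treated planar families with any number of parameters, and asked for analogues in $\RR^n$.

In higher dimensions, the supremum over one parameter is now understood. Bourgain's circular maximal theorem \cite{Bourgain} was extended to $\RR^3$ in \cite{BGHS,KLO1} and to $\RR^4$ in \cite{GMO}. Recently Gan, Oh and Shin \cite{GOS} obtained the sharp range $p>n$ in every dimension. For the Wolff problem, see \cite{HKLO,Wang}. Sobolev embedding and the sharp local smoothing estimate of Gan, Maldague and Oh \cite{GMO} give \eqref{wolffBound} for $p\geq4n-4$, so this route misses the critical exponent even for circles. To our knowledge, the sharp range in \eqref{wolffBound} was not known for any $n\geq3$.

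\subsection{New results}
\begin{thm}\label{wolffThm}
For every $n\geq2$ and every nondegenerate curve $\gamma$, the estimate \eqref{wolffBound} holds for all $\eps>0$ if and only if $p\geq2n-1$.
\end{thm}

We deduce this from a variable coefficient theorem.

\begin{defn}
Let $U\subset\RR^N$ be open. A family of functions $(f_u)_{u\in U}$ on $[0,1]$, jointly smooth in $(u,\theta)$, is \emph{cinematic} if for each $\theta$ the map
\[
u\mapsto\big(f_u(\theta),f_u'(\theta),\dots,f_u^{(N-1)}(\theta)\big)
\]
is a diffeomorphism onto its image.

Let $N\geq n\geq2$, and let $V\subset\RR^n$ be open. A smooth family of curves $\Gamma_u\colon[0,1]\to V$, $u\in U$, is \emph{osculating} if there are cinematic families $(f_u)_{u\in U}$ and $(g_y)_{y\in V}$ such that, whenever $y=\Gamma_u(\theta)$,
\begin{equation}\label{osc}
g_y^{(l)}(\theta)=f_u^{(l)}(\theta)\quad(0\leq l\leq n-1),\qquad g_y^{(n)}(\theta)\neq f_u^{(n)}(\theta).
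\end{equation}
\end{defn}

The curves $v+t\gamma$, $t>0$, form an osculating family with $N=n+1$; see Section \ref{dilSec}. For any osculating family, put
\[
A^\delta\phi(u)=\int_0^1\delta^{-n}\int_{B(\Gamma_u(\theta),\delta)}|\phi(y)|\,dy\,d\theta .
\]

\begin{thm}\label{mainThm}
Let $(\Gamma_u)$ be an osculating family, let $U_0\subset U$ be compact, and let
\[
n-1\leq\alpha\leq N-1,\qquad p\geq(n-1)(N-\alpha)+1.
\]
For every $\eps>0$ there is a constant $C_\eps$ with the following property. If $0<\delta\leq1$ and $\mu$ is a measure on $U_0$ with $\mu(B(u,r))\leq r^\alpha$ for all $u$ and all $\delta\leq r\leq1$, then
\begin{equation}\label{mainBound}
\norm{A^\delta\phi}_{L^p(\mu)}\leq C_\eps\delta^{-\eps}\norm{\phi}_{L^p(\RR^n)}.
\end{equation}
\end{thm}

The analogue of Wolff's theorem is the case $\alpha=n-1$. In that case the range of $p$ is sharp for every osculating family.

\begin{rem}
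If $n=2$ and the $g_y$ are the affine functions, then $\Gamma_u$ is the Legendre transform of the graph of $f_u$. This transform preserves orders of contact, and a compact family of graphs can be made strictly convex by a change of variables. Hence every planar cinematic family is locally osculating. The $L^3$ estimate of \cite{Zahl1} corresponds to $(n,N,\alpha)=(2,3,1)$, and the Kakeya-type maximal estimates of \cite{Zahl2} correspond to $n=2$ and integer $\alpha$.
\end{rem}

For dilates with $\alpha>n-1$, the thickening can be removed. Fix a nonzero $0\leq\chi\in C_c^\infty((0,1))$, and put $A\phi(v,t)=\int\phi(v+t\gamma(\theta))\chi(\theta)\,d\theta$.

\begin{cor}\label{fractalCor}
Let $n\geq3$ and $n-1<\alpha\leq n$. Let $\mu$ be a measure on $\RR^n\times[1,2]$ with $\mu(B(u,r))\leq r^\alpha$ for all $u$ and all $r\leq1$. Then for Schwartz functions $\phi$,
\[
\norm{A\phi}_{L^p(\mu)}\leq C\norm{\phi}_{L^p(\RR^n)},\qquad p>(n-1)(n+1-\alpha)+1,
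\]
with $C$ independent of $\mu$. This fails if $p<(n-1)(n+1-\alpha)+1$.
\end{cor}

Taking $\alpha=n$ and $\mu$ supported on a graph $t=t(v)$, we obtain a new proof that $\sup_{1\leq t\leq2}|A\phi(\cdot,t)|$ is bounded on $L^p$ for $p>n$, a result of \cite{GOS}. For circular averages relative to fractal measures, see \cite{HKL}.

The proof also yields a Furstenberg estimate. Write $|X|_\delta$ for the $\delta$--covering number of $X$. A nonempty bounded set $X$ is a \emph{$(\delta,s,C)$--set} if $|X\cap B|_\delta\leq Cr^s|X|_\delta$ for every ball $B$ of radius $r\in[\delta,1]$.

\begin{thm}\label{furstThm}
Let $(f_u)$ be a cinematic family with $N\geq2$ parameters, and let $U_0\subset U$ be compact. Let $0<s\leq1$, $0<t\leq N$, and
\[
b_*=\min\Big\{1,\ \min_{1\leq j\leq N}\Big(\frac tj+\frac{(j-1)s}2\Big)\Big\}.
\]
For every $\eps>0$ there is $\eta>0$ such that the following holds for small $\delta$. Let $X\subset U_0$ be a $(\delta,t,\delta^{-\eta})$--set. For each $u\in X$, let $\Theta_u\subset[0,1)$ be a $(\delta,s,\delta^{-\eta})$--set satisfying
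\begin{equation}\label{regular}
|\Theta_u|_r\leq\delta^{-\eta}r^{-s},\qquad\delta\leq r\leq1.
\end{equation}
Then $|\{(\theta,f_u(\theta))\colon u\in X,\ \theta\in\Theta_u\}|_\delta\geq\delta^{-s-b_*+\eps}$. The exponent is sharp for polynomials of degree less than $N$.
\end{thm}

No regularity is required of $X$. We do not remove the hypothesis \eqref{regular}. For results without it, see \cite{RW} for lines, \cite{Zahl2} for $t\leq s$, and \cite{GHORT,Xie} for $N=3$.

\subsection{Proof sketch}
A counterexample to Theorem \ref{mainThm} produces a random pair $(u,\theta)$. Let $F(x,a_0,\dots,a_{N-1})$ be the normalized entropy of the following data: the interval of length $\delta^x$ containing $\theta$, and each derivative $f_u^{(l)}$ on that interval to precision $\delta^{a_l}$. In the limit $\delta\to0$, the function $F$ is Lipschitz and submodular.

Suppose that $a_l-a_{l+1}=x$ and that the other such differences are smaller. Then the functions $f_u^{(l)}$ behave like lines, and planar incidence estimates relate $\partial F/\partial a_l$ to $\partial F/\partial a_{l+1}$. The difficulty lies on the \emph{walls}, where several consecutive differences equal $x$. These correspond to higher order tangencies, and rescaling there returns the original problem. We show that submodularity forces $F$ to be differentiable at almost every point of a wall, including in directions transverse to it. Consequently all of the planar inequalities hold there at once.

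We then apply a minimum principle twice. The first application bounds the entropy of the Knapp boxes from below. The second, with $(g_y)$ in place of $(f_u)$, passes from the Knapp boxes to the $\delta$--balls in $\RR^n$. The only substantial external input to Theorem \ref{mainThm} is the Furstenberg estimate for lines of Orponen--Shmerkin \cite{OS} and Ren--Wang \cite{RW}.

Several ingredients come from earlier work. The boxes are versions of the tangency prisms of \cite{Zahl2}. Local entropy methods for projections go back to \cite{HS}. Submodular Lipschitz branching functions of several variables were used by Cohen, Pohoata and Zakharov \cite{CPZ}, and submodularity for anisotropic boxes by B\'enard and He \cite{BH}; see \cite{CSWZ} for related projection theorems. The second minimum principle takes the place of a multilinear reduction such as the one in \cite{KLO1}.

\section{Proof of Theorem \ref{mainThm}}
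\subsection{Initial reductions}
We may assume that $\delta$ is dyadic. By interpolation with $L^\infty$, we may take $p=(n-1)(N-\alpha)+1$. Note that $p\geq n$. It suffices to prove the following.

\begin{lem}\label{restrictedLem}
Let $E$ be a union of dyadic $\delta$--cubes, let $0<\lambda\leq1$, and put
\[
\Theta_u=\{\theta\in[0,1)\colon\Gamma_u(\theta)\in E\},\qquad X=\{u\in U_0\colon|\Theta_u|\geq\lambda\}.
\]
Then $\lambda^p\mu(X)\leq C_\eps\delta^{-\eps}|E|$.
\end{lem}

To see this, let $\tilde\phi$ be equal on each $\delta$--cube $Q$ to the average of $|\phi|$ over $3Q$. Then $\norm{\tilde\phi}_p\lesssim\norm\phi_p$ and $A^\delta\phi(u)\lesssim\int\tilde\phi(\Gamma_u(\theta))\,d\theta$. If $\norm{\tilde\phi}_p=1$, only the values of $\tilde\phi$ in $[\delta,\delta^{-n}]$ matter. Decomposing these values dyadically and integrating the lemma in $\lambda\in[\delta^n,1]$ gives \eqref{mainBound}, at the cost of a power of $\log(1/\delta)$.

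Suppose that Lemma \ref{restrictedLem} fails. Then for some $\eps_0>0$ and a sequence $\delta\to0$, there are examples with $E\neq\emptyset$ and
\begin{equation}\label{counter}
|E|\leq\delta^{\eps_0}\lambda^p\mu(X).
\end{equation}
Since $|E|\geq\delta^n$ and $\mu(X)\lesssim1$, we may assume that $\lambda=\delta^{d+o(1)}$ and $\mu(X)=\delta^{\kappa+o(1)}$, where $0\leq d,\kappa<\infty$. Choose $u$ at random according to $\mu|_X/\mu(X)$, choose $\theta$ uniformly from $\Theta_u$, and let $y=\Gamma_u(\theta)$.

\subsection{Entropy functions}\label{entSec}
The construction of $F$ and $\sigma$ below applies to any cinematic family and any sequence of random pairs $(u,\theta)\in U_0\times[0,1)$. Let
\[
\cD_N=\{z=(x,a_0,\dots,a_{N-1})\in[0,\infty)^{1+N}\colon 0\leq a_l-a_{l+1}\leq x\text{ for }0\leq l\leq N-2\}.
\]
We call $a_l-a_{l+1}$ the \emph{$l$--th gap}. We order $\cD_N$ coordinatewise; it is closed under the coordinatewise maximum $z\vee z'$. Write $|z|$ for the $\ell^1$ norm, $e_x,e_0,\dots,e_{N-1}$ for the coordinate vectors, and $\one$ for the vector $a=(1,\dots,1)$.

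Let $[r]_t$ be the dyadic interval containing $r$ whose length lies in $[\delta^t,2\delta^t)$, and let $\theta_x$ be the left endpoint of $[\theta]_x$.

\begin{defn}
For $z=(x,a)\in\cD_N$, let $\cP_z$ be the partition of $U_0\times[0,1)$ determined by $[\theta]_x$ and the intervals $[f_u^{(l)}(\theta_x)]_{a_l}$, $0\leq l<N$. For two partitions, we write $\cP\preceq\cQ$ if each cell of $\cQ$ meets $O(1)$ cells of $\cP$. They are \emph{equivalent} if also $\cQ\preceq\cP$.
\end{defn}

\begin{lem}\label{boxLem}
If $z\leq z'$, then $\cP_z\preceq\cP_{z'}$, and each cell of $\cP_z$ meets $O(\delta^{-|z'-z|})$ cells of $\cP_{z'}$. For all $z,z'\in\cD_N$, the partitions $\cP_{z\vee z'}$ and $\cP_z\vee\cP_{z'}$ are equivalent.
\end{lem}
\begin{proof}
Let $(x,a)\in\cD_N$ and $f=f_u-f_{\tilde u}$. Suppose that $|f^{(l)}(\theta)|\lesssim\delta^{a_l}$ for all $l<N$, at some point $\theta$. The cinematic condition and compactness give $\norm f_{C^N}\lesssim|u-\tilde u|\lesssim\delta^{a_{N-1}}$. Thus if $|\theta'-\theta|\lesssim\delta^x$, then
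\begin{equation}\label{taylor}
f^{(l)}(\theta')=\sum_{k=l}^{N-1}f^{(k)}(\theta)\frac{(\theta'-\theta)^{k-l}}{(k-l)!}+O(\delta^{a_l+x}).
\end{equation}
Since $a_k+(k-l)x\geq a_l$, the bounds $|f^{(l)}|\lesssim\delta^{a_l}$ hold at $\theta'$ as well. Hence, up to constants, we may evaluate the derivatives defining $\cP_z$ at any common point of $[\theta]_x$. Each assertion follows by evaluating at the left endpoint of the shorter of the two intervals involved.
\end{proof}

A sequence of partitions $\cP$ has \emph{exponent} $e$ if $\log_\delta\PP(\cP(\omega))\to e$ in probability, where $\cP(\omega)$ is the cell containing the random point $\omega$. We pass to a subsequence and condition on events of probability $\delta^{o(1)}$. By Lemma \ref{uniformLem} in the appendix, we can arrange that $\cP_z$ has an exponent $F(z)$ for every rational $z\in\cD_N$. By Lemmas \ref{boxLem} and \ref{compareLem}, the same then holds for every $z\in\cD_N$, and any partition equivalent to $\cP_z$ also has exponent $F(z)$.

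Writing $H$ for Shannon entropy, we have $F(z)=\lim H(\cP_z)/\log(1/\delta)$. After passing to a further subsequence, the limit
\[
\sigma(x)=\lim H([\theta]_x\mid u)/\log(1/\delta)
\]
exists for all $x\geq0$. Both $\sigma(x)$ and $D(x)=x-\sigma(x)$ are nondecreasing and vanish at $0$.

For points of $\cD_N$, we have
\begin{align}
0\leq F(z')-F(z)&\leq|z'-z|&&\text{if }z\leq z',\label{lip}\\
F(z'\vee z'')-F(z'')&\leq F(z')-F(z)&&\text{if }z\leq z'\text{ and }z\leq z'',\label{submod}\\
F(x',a)-F(x,a)&\geq\sigma(x')-\sigma(x)&&\text{if }x\leq x'.\label{thetaInc}
\end{align}
The first is immediate from Lemma \ref{boxLem}, and it shows that $F$ is Lipschitz. The second follows from $H(\cP_{z'}\mid\cP_{z''})\leq H(\cP_{z'}\mid\cP_z)+O(1)$. The third holds because $u$ and $[\theta]_x$ determine the cell of $\cP_{(x,a)}$.

Return now to the counterexample \eqref{counter}. We perform the construction simultaneously for the family $(g_y)$ and the pair $(y,\theta)$. This gives a function $G$ on $\cD_n$ that satisfies \eqref{lip} and \eqref{submod}.

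The conditioning increases the law of $u$ by a factor of at most $\delta^{-o(1)}$. The same is true of the conditional law of $\theta$ given $u$, outside a set of $u$ of probability $o(1)$. A cell of $\cP_{(0,b\one)}$ confines $u$ to a ball of radius $O(\delta^b)$, and $y$ lies in one of $\delta^{-n}|E|$ cubes. Therefore
\begin{equation}\label{data}
\begin{gathered}
F(0,b\one)\geq\alpha b-\kappa\quad(0\leq b\leq1),\qquad D(1)\leq d,\\
G(0,\one)\leq n-\kappa-pd-\eps_0.
\end{gathered}
\end{equation}

\subsection{Reduction to two entropy inequalities}
Let $\cU_x$ be the compact set of $a\in[0,1]^N$ such that $(x,a)\in\cD_N$ and the sequence of gaps is \emph{unimodal}, that is, first nondecreasing and then nonincreasing. For $\beta\in[0,1]^N$, put
\[
\iota(\beta)=\sum_{k<l}\beta_k(1-\beta_l).
\]

\begin{lem}\label{curveLem}
Let $F,\sigma,D$ be constructed as in Section \ref{entSec}. Let $0\neq\beta\in[0,1]^N$, and suppose that $F(0,b\one)\geq|\beta|b-\kappa$ for $0\leq b\leq1$. Let $0\leq x\leq1$ and $a\in\cU_x$.
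\begin{enumerate}
\item[(i)] If at most one entry of $\beta$ lies in $(0,1)$, then
\[
F(x,a)\geq\sigma(x)+\beta\cdot a-\kappa-\iota(\beta)D(x).
\]
\item[(ii)] If $\sigma'=s>0$ on $(0,1)$ and $\beta_l-\beta_{l+1}\leq s$ for all $l$, then
\[
F(x,a)\geq sx+\beta\cdot a-\kappa.
\]
\end{enumerate}
\end{lem}

For $0\leq x\leq b\leq1$, define $a(x,b)\in\RR^n$ by
\[
a_l(x,b)=\min\{1,\ b+(n-1-l)x\}.
\]
Let $\bar a(x)\in\RR^N$ be $a(x,x)$ followed by $N-n$ zeros. Then $\bar a(x)\in\cU_x$. This vector describes a Knapp box of length $\delta^x$, thickened by $\delta$.

\begin{lem}\label{pointLem}
For the functions $F$ and $G$ associated with an osculating family,
\[
G(0,\one)-n+nD(1)\geq\min_{0\leq x\leq1}\big(F(x,\bar a(x))-|\bar a(x)|+nD(x)\big).
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{restrictedLem}, assuming Lemmas \ref{curveLem} and \ref{pointLem}]
Let the first $n-1$ entries of $\beta$ equal $1$. Distribute a further mass $\alpha-(n-1)$ by filling the other entries from the last one backwards. Then $|\beta|=\alpha$, at most one entry is fractional, and
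\[
\iota(\beta)=(n-1)(N-\alpha)=p-1.
\]
Since $\bar a_{n-1}(x)=x$, we have $\beta\cdot\bar a(x)\geq|\bar a(x)|-x$. Lemma \ref{curveLem}(i) therefore gives
\[
F(x,\bar a(x))-|\bar a(x)|\geq-\kappa-pD(x).
\]
Since $p\geq n$ and $D$ is nondecreasing, Lemma \ref{pointLem} now gives $G(0,\one)\geq n-\kappa-pD(1)$. This contradicts \eqref{data}.
\end{proof}

\subsection{Differentiability on walls}
The results of this subsection and the next apply to both $F$ and $G$.

\begin{defn}
Fix indices $i\leq j$, and fix values of $a_l$ for $l\notin[i,j]$. The corresponding \emph{wall} $W$ consists of the points of $\cD_N$ with these values such that:
\begin{itemize}
\item $x>0$ and $a_j>0$;
\item the gaps with indices $i,\dots,j-1$ equal $x$, and all others are less than $x$;
\item the gaps with indices $i-1$ and $j$, when they exist, are positive.
\end{itemize}
\end{defn}

Thus $W$ is an open subset of a two-dimensional plane, with coordinates $(x,a_j)$. With $c_l=j-l$, its directions are spanned by
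\[
\zeta=\sum_{l=i}^je_l,\qquad\xi=e_x+\sum_{l=i}^jc_le_l.
\]
Let $\cC$ be the convex cone of vectors $w\in\operatorname{span}(e_x,e_i,\dots,e_j)$ such that $w_l-w_{l+1}\leq w_x$ for $i\leq l<j$. It contains $\pm\zeta$, $\pm\xi$ and $e_j$, and $e_x$ lies in its interior. If $z\in W$ and $w\in\cC$ is small, then $z+w\in\cD_N$.

\begin{lem}\label{diffLem}
For almost every $z\in W$, there is a vector $q=(q_x,q_i,\dots,q_j)$ with entries in $[0,1]$ such that
\begin{equation}\label{diff}
F(z+w)=F(z)+q\cdot w+o(|w|),\qquad w\in\cC,\ w\to0.
\end{equation}
\end{lem}
\begin{proof}
Fix a compact rectangle $R\subset W$. Let $F_\eta(z)=\int F(z+\eta w)\psi(w)\,dw$, where $\psi$ is a smooth probability density with compact support in the interior of $\cC$. For small $\eta$, the function $F_\eta$ is smooth in the variables $x,a_i,\dots,a_j$ near each small translate $R+w$, $w\in\cC$. By \eqref{lip}, its first derivatives lie in $[0,1]$. By \eqref{submod}, we have $m_{kl}=-\partial_k\partial_lF_\eta\geq0$ for distinct $k,l\in\{x,i,\dots,j\}$.

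With all sums taken over $[i,j]$, direct computation gives
\begin{align*}
\partial_\zeta\partial_xF_\eta&=-\sum_lm_{xl},\\
\sum_lc_l(\partial_\xi-c_l\partial_\zeta)\partial_lF_\eta&=\sum_{k<l}(c_k-c_l)^2m_{kl}-\sum_lc_lm_{xl}.
\end{align*}
The left sides are derivatives of bounded functions in directions parallel to $W$, so their integrals over $R+w$ are bounded. Using the first identity and then the second, we obtain
\begin{equation}\label{mixed}
\int_R|\partial_k\partial_lF_\eta(z+w)|\,dz\leq C\qquad(k\neq l),
\end{equation}
uniformly for small $\eta$ and small $w\in\cC$.

Put $\zeta_x=\xi$, and $\zeta_k=\zeta$ for $i\leq k\leq j$. For $0\leq r\leq1$, the points $z+rw$ and $z+rw_k\zeta_k$ have the same $k$--th coordinate, and the segment between them lies in $z+\cC$. By \eqref{mixed}, the values of $\partial_kF_\eta$ at these two points differ by $O(|w|)$ in $L^1(R)$. Hence
\[
\int_R\Big|F_\eta(z+w)-F_\eta(z)-\sum_kw_k\int_0^1\partial_kF_\eta(z+rw_k\zeta_k)\,dr\Big|\,dz\lesssim|w|^2.
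\]
The derivatives here are evaluated on $W$. Let $\eta\to0$ along a sequence for which each $\partial_kF_\eta$ converges weak-$*$, on a neighborhood of $R$ in $W$, to a function $q_k$ with values in $[0,1]$. By weak lower semicontinuity, the same inequality holds with $F$ and $q_k$ in place of $F_\eta$ and $\partial_kF_\eta$.

Apply this to $2^{-m}w$, multiply by $2^m$, and sum over large $m$. For almost every $z$, the resulting integrands tend to zero. Lebesgue's differentiation theorem along lines then gives
\[
2^m\big(F(z+2^{-m}w)-F(z)\big)\to q(z)\cdot w
\]
for almost every $z$ and every $w$ in a countable dense subset of $\cC$. Since $F$ is Lipschitz, the convergence is uniform on bounded subsets of $\cC$. This proves \eqref{diff}.
\end{proof}

\subsection{The planar input}
We use the following form of \cite[Theorem 4.1]{RW}. It is obtained by identifying a tube with its slope and intercept, and pigeonholing the sizes of the sets $\Theta_Y$.

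\begin{prop}[Ren--Wang]\label{RWProp}
Given $s\in(0,1]$, $t\in(0,2]$ and $\eps>0$, there is $\eta>0$ such that the following holds for small $\Delta$. Let $P\subset[-2,2]^2$ be a $(\Delta,t,\Delta^{-\eta})$--set. For each $Y=(Y_0,Y_1)\in P$, let $\Theta_Y\subset[0,2]$ be a $(\Delta,s,\Delta^{-\eta})$--set. Then
\[
|\{(\vartheta,Y_0+\vartheta Y_1)\colon Y\in P,\ \vartheta\in\Theta_Y\}|_\Delta\geq\Delta^{-s-\min\{t,(s+t)/2,1\}+\eps}.
\]
\end{prop}

\begin{lem}\label{localLem}
Suppose that \eqref{diff} holds at $z=(x,a)\in W$. If $i\leq l<j$, $q_x>0$ and $q_{l+1}>0$, then
\begin{equation}\label{local}
q_l\geq\min\{1,\ q_{l+1}+q_x\}.
\end{equation}
In particular, $q_i\geq\dots\geq q_j$ whenever $q_x>0$.
\end{lem}
\begin{proof}
Put $s=q_x$ and $t=q_l+q_{l+1}$. Fix $\eps>0$. We choose $\eta$, then $h$, and then $\delta$ sufficiently small, and we put $\Delta=\delta^h$. Let
\[
z_1=z-2h\sum_{i\leq k<l}(l-k)e_k+2h\sum_{l+1<k\leq j}(k-l-1)e_k.
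\]
The coordinates $x,a_l,a_{l+1}$ are unchanged, and every gap of $z_1$ other than the $l$--th is at most $x-2h$. Put $z_2=z_1+h(e_l+e_{l+1})$. For $0\leq r\leq1$, consider the partitions
\[
\mathcal A_r=\cP_{z_1+rh(e_l+e_{l+1})},\qquad
\mathcal B_r=\cP_{z_2}\vee[\theta]_{x+rh},\qquad
\mathcal E=\cP_{z_1}\vee\cP_{z_1+h(e_x+e_l)}.
\]
All of them refine $\mathcal A_0=\cP_{z_1}$, and $\mathcal B_r$ is equivalent to $\cP_{z_2+rhe_x}$. By \eqref{diff}, their exponents exceed $F(z_1)$ by
\[
hrt,\qquad h(t+rs),\qquad h(s+q_l),
\]
respectively, with errors at most $\eta h$.

Let $r$ range over a finite $\eta$--net of $[0,1]$ containing $0$ and $1$. Call a point \emph{typical} if each of its cells in these finitely many partitions has probability within a factor $\Delta^{-\eta}$ of the value given by the exponent. Typical points have probability $1-o(1)$. Choose a cell $Q$ of $\cP_{z_1}$ in which they have conditional probability at least $1/2$.

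Fix a parameter $u_0$ occurring in $Q$. For $(u,\theta)\in Q$, let $f=f_u-f_{u_0}$, and define
\[
Y=\big(\delta^{-a_l}f^{(l)}(\theta_x),\ \delta^{-a_{l+1}}f^{(l+1)}(\theta_x)\big),\qquad\vartheta=\delta^{-x}(\theta-\theta_x).
\]
Within $Q$, the cells of $\mathcal A_r$ correspond to a grid in $Y$ with sides comparable to $\Delta^r$. Retain those cells of $\mathcal A_1$ in $Q$ in which typical points have conditional probability at least $1/4$. Choose one value of $Y$ from each, and call the resulting set $P$. Let $\Theta_Y$ consist of the values of $\vartheta$ at typical points of the corresponding cell.

The retained cells carry at least a quarter of the mass of $Q$. Each has relative mass $\Delta^{t+O(\eta)}$, and the cell of $\mathcal A_r$ containing it has relative mass $\Delta^{rt+O(\eta)}$. Thus $P$ is a $(\Delta,t,\Delta^{-O(\eta)})$--set. The same argument with $\mathcal B_r$ shows that each $\Theta_Y$ is a $(\Delta,s,\Delta^{-O(\eta)})$--set.

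Apply \eqref{taylor} with the exponents of $z_1$. The terms with $k\geq l+2$ are $O(\delta^{a_l+h})$, and so is the remainder. Hence
\[
\delta^{-a_l}f^{(l)}(\theta_{x+h})=Y_0+\vartheta Y_1+O(\Delta).
\]
A cell of $\mathcal E$ in $Q$ therefore determines $(\vartheta,Y_0+\vartheta Y_1)$ up to $O(\Delta)$. At most $\Delta^{-s-q_l-O(\eta)}$ such cells contain a typical point. Applying Proposition \ref{RWProp} and letting $\eps,\eta\to0$, we obtain
\[
q_l\geq\min\Big\{q_l+q_{l+1},\ \frac{q_x+q_l+q_{l+1}}2,\ 1\Big\}.
\]
Since $q_{l+1}>0$, this gives \eqref{local}.
\end{proof}

\subsection{Proof of Lemma \ref{pointLem}}
We first record two consequences of \eqref{osc}. Taylor's theorem gives $|(f_u-g_y)^{(l)}(\theta_x)|\lesssim\delta^{(n-l)x}$ for $l<n$. The two families therefore define equivalent partitions at the Knapp scales, and
\begin{equation}\label{knapp}
G(x,a(x,x))=F(x,\bar a(x)).
\end{equation}

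Next, suppose that $(x,a)$ and $(x,a+he_{n-1})$ lie in $\cD_n$, where $h>0$ and $0<x\leq b=a_{n-1}$. We claim that
\begin{equation}\label{along}
G(x,a+he_{n-1})-G(x,a)\geq\sigma(b+h)-\sigma(b).
\end{equation}
Fix $u$, and let $\dot g$ be the derivative of the function-valued map $\theta\mapsto g_{\Gamma_u(\theta)}$ at $\theta$. Differentiating \eqref{osc} gives
\begin{equation}\label{gdot}
\dot g^{(l)}(\theta)=0\quad(l\leq n-2),\qquad|\dot g^{(n-1)}(\theta)|\sim1.
\end{equation}
Thus on $[\theta]_x$, the function $\theta\mapsto g^{(l)}_{\Gamma_u(\theta)}(\theta_x)$ has derivative $O(\delta^{(n-1-l)x})$. For $l=n-1$ and small $\delta$, it is uniformly bi-Lipschitz.

Since $a_l\leq b+(n-1-l)x$, the pair $(u,[\theta]_b)$ determines the $(x,a)$--cell of $(y,\theta)$ up to $O(1)$ choices. Together with the $(x,a+he_{n-1})$--cell, it determines $[\theta]_{b+h}$ up to $O(1)$ choices. The conditional entropy of the second cell given the first is therefore at least $H([\theta]_{b+h}\mid u,[\theta]_b)-O(1)$. This proves \eqref{along}.

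On the triangle $0\leq x\leq b\leq1$, define the Lipschitz function
\[
\Psi(x,b)=G(x,a(x,b))-|a(x,b)|+nD(b).
\]
The left side in Lemma \ref{pointLem} is $\Psi(0,1)$. By \eqref{knapp}, the right side is $\min_x\Psi(x,x)$. It thus suffices to show that for each $\eps>0$, every minimizer $(x_0,b_0)$ of $\Psi(x,b)+\eps(b-x)$ satisfies $x_0=b_0$.

Suppose that $x_0<b_0$. Put $a^*=a(x_0,b_0)$ and $\psi(h)=G(x_0+h,a^*)$. By \eqref{lip} and minimality, for small $h>0$ we have
\[
\psi(h)-\psi(0)\geq\Psi(x_0+h,b_0)-\Psi(x_0,b_0)\geq\eps h.
\]
Hence $\{h>0\colon\psi'(h)>0\}$ has positive measure in every neighborhood of $0$.

Away from finitely many lines in the triangle, the point $(x,a(x,b))$ lies in one of finitely many walls. Its indices $i,\dots,n-1$ are those with $a_l(x,b)<1$. By Lemma \ref{diffLem} and Fubini's theorem, we can choose arbitrarily small $h>0$ such that $\psi'(h)>0$ and, for $x=x_0+h$, the function $G$ satisfies \eqref{diff} at $(x,a(x,b))$ for almost every $b$.

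If $x<b\leq b_0-nh$, then $a(x,b)\leq a^*$, so \eqref{submod} gives $q_x\geq\psi'(h)>0$. By Lemma \ref{localLem} and \eqref{along}, we have $q_i\geq\dots\geq q_{n-1}\geq\sigma'(b)$ for almost every such $b$. Therefore
\[
\partial_b\Psi(x,b)=\sum_{l=i}^{n-1}(q_l-1)+n(1-\sigma'(b))\geq0.
\]
Integrating and letting $h\to0$, we find that $\Psi(x_0,b)\leq\Psi(x_0,b_0)$ for $x_0<b<b_0$. This contradicts the choice of $(x_0,b_0)$.\qed

\subsection{Proof of Lemma \ref{curveLem}}
Fix $0<\eps<1$, and put $\tilde\beta=(1-\eps)\beta+\eps N^{-1}|\beta|\one$. Its entries lie in $(0,1]$, and $|\tilde\beta|=|\beta|$. Define
\[
m(x)=\min_{a\in\cU_x}\big(F(x,a)-\tilde\beta\cdot a\big),\qquad0\leq x\leq1.
\]
By hypothesis, $m(0)\geq-\kappa$. The function $m$ is Lipschitz. Indeed, if $x'<x$ then $\cU_{x'}\subset\cU_x$. In the other direction, multiplying all gaps by $x'/x$ while fixing $a_{N-1}$ moves a point of $\cU_x$ into $\cU_{x'}$ by a distance $O(x-x')$.

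Let $x\in(0,1)$ be a Lebesgue point of $\sigma'$ at which $m$ is differentiable, and put $S=\sigma'(x)$. We shall prove that
\begin{equation}\label{goal}
m'(x)\geq
\begin{cases}
S-\iota(\beta)(1-S)-O(\eps)&\text{in case (i)},\\
S&\text{in case (ii)}.
\end{cases}
\end{equation}
The lemma then follows by integrating and letting $\eps\to0$.

Let $a$ attain $m(x)$. If all its gaps are less than $x$, then $a\in\cU_{x-\tau}$ for small $\tau>0$, and \eqref{thetaInc} gives $m'(x)\geq S$. Otherwise, by unimodality, the gaps equal to $x$ have consecutive indices $i,\dots,j-1$. All sums below are over $[i,j]$.

For a real number $c\in[i,j]$, put
\[
a^c(\tau)=a+\tau\sum_l(l-c)e_l,\qquad I_c(\tau)=F(x,a)-F(x-\tau,a^c(\tau)).
\]
This motion reduces the largest gaps to $x-\tau$. It does not decrease the two adjacent gaps, and it leaves the others unchanged. The moving coordinates remain in $[a_j,a_i]$. Thus $a^c(\tau)\in\cU_{x-\tau}$ for small $\tau>0$, and
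\begin{equation}\label{compete}
m'(x)\geq\liminf_{\tau\to0^+}\frac{I_c(\tau)}\tau+\sum_l(l-c)\tilde\beta_l.
\end{equation}
Let $W$ be the wall with indices $i,j$ whose remaining coordinates are those of $a$. By \eqref{thetaInc}, we have $q_x\geq\sigma'$ almost everywhere on $W$, where $\sigma'$ is evaluated at the first coordinate. We make three choices of $c$.

\medskip
\noindent\emph{First choice: case (i) with $S=0$.}
In some order, the entries $\beta_i,\dots,\beta_j$ consist of $r$ ones, one further number $\varphi\in[0,1]$, and zeros, where $0\leq r\leq j-i$. Take $c=j-r$. By \eqref{lip},
\[
I_c(\tau)\geq-\tau\sum_l(l-c)_+=-\tau\binom{r+1}2.
\]
Also,
\[
\sum_l(j-l)\beta_l=\sum_{k<l}\beta_k(1-\beta_l)+\sum_{k<l}\beta_k\beta_l\leq\iota(\beta)+\binom r2+r\varphi.
\]
It follows that
\[
\sum_l(l-c)\beta_l=r(r+\varphi)-\sum_l(j-l)\beta_l\geq\binom{r+1}2-\iota(\beta).
\]
Now \eqref{compete} gives $m'(x)\geq-\iota(\beta)-O(\eps)$, as required.

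\medskip
\noindent\emph{Second choice: case (i) with $0<S\leq1/2$.}
Take $c=(i+j)/2$. For small $\tau$, the segment $(x-\tau',a^c(\tau'))$, $0<\tau'\leq\tau$, lies in $W$. On almost every nearby parallel segment in $W$, the function $F$ decreases at the rate $q_x-\sum(l-c)q_l$. Where $\sigma'>0$, Lemma \ref{localLem} shows that $q_l$ is nonincreasing in $l$, so this rate is at least $\sigma'$. Elsewhere the rate is bounded, and the set $\{\sigma'=0\}$ has density zero at $x$.

By continuity, the integrated bound also holds on the original segment. Thus $I_c(\tau)\geq S\tau-o(\tau)$. Since $\beta_k-\beta_l\leq\beta_k(1-\beta_l)$, we also have
\[
\sum_l(l-c)\beta_l=-\frac12\sum_{k<l}(\beta_k-\beta_l)\geq-\frac12\iota(\beta).
\]
As $1/2\leq1-S$, the bound \eqref{goal} follows from \eqref{compete}.

\medskip
\noindent\emph{Third choice: case (i) with $S>1/2$, and case (ii).}
Take $c=j$. For small $h>0$ we have $a+he_j\in\cU_x$. By minimality, the function $\psi(h)=F(x,a+he_j)$ satisfies $\psi(h)-\psi(0)\geq\tilde\beta_jh$. Hence $\{h>0\colon\psi'(h)\geq\tilde\beta_j\}$ has positive measure in every neighborhood of $0$.

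Fix a small $\tau>0$. The points
\[
z(h,\tau')=(x-\tau',a^j(\tau'))+h\zeta,\qquad0<h<\tau'<\tau,
\]
lie in $W$. By Lemma \ref{diffLem}, we can choose arbitrarily small $h$ with $\psi'(h)\geq\tilde\beta_j$ such that \eqref{diff} holds at $z(h,\tau')$ for almost every $\tau'$.

We have $z(h,\tau')\leq(x,a+he_j)$, with equality in the coordinate $a_j$. Thus \eqref{submod} gives $q_j\geq\psi'(h)\geq\tilde\beta_j>0$ along this segment. For almost every $\tau'$ with $\sigma'(x-\tau')>0$, repeated use of \eqref{local} gives
\[
q_l\geq\min\{1,\ \tilde\beta_j+(j-l)\sigma'(x-\tau')\},\qquad i\leq l\leq j.
\]
Along the segment, $F$ decreases at the rate $q_x+\sum(j-l)q_l$. We integrate, let $h\to0$, and then let $\tau\to0$. Since $x$ is a Lebesgue point and $S>0$, \eqref{compete} yields
\begin{equation}\label{third}
m'(x)\geq S+\sum_l(j-l)\Big(\min\{1,\ \tilde\beta_j+(j-l)S\}-\tilde\beta_l\Big).
\end{equation}

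In case (ii) we have $\tilde\beta_l-\tilde\beta_{l+1}\leq S$, so every summand is nonnegative. In case (i), the summands with $j-l\geq2$ are nonnegative because $S>1/2$. The summand with $l=j-1$ is at least $-(\beta_{j-1}-\beta_j-S)_+$, and
\[
(\beta_{j-1}-\beta_j-S)_+\leq(1-S)(\beta_{j-1}-\beta_j)_+\leq(1-S)\iota(\beta).
\]
This proves \eqref{goal}. Lemma \ref{curveLem} and Theorem \ref{mainThm} follow.\qed

\section{Consequences and examples}
\subsection{Translates and dilates}\label{dilSec}
Define $\nu(\theta)\in\RR^n$ by $\nu\cdot\gamma^{(k)}=0$ for $1\leq k<n$ and $\nu\cdot\gamma^{(n)}=1$. For $k\geq1$, differentiation shows that $\nu^{(l)}\cdot\gamma^{(k)}$ equals $0$ if $k+l<n$, and equals $(-1)^l$ if $k+l=n$. Thus $\nu,\dots,\nu^{(n-1)}$ are linearly independent, and the family $g_y=y\cdot\nu$ is cinematic.

Put $f_{(v,t)}=(v+t\gamma)\cdot\nu$. Then
\[
f_{(v,t)}^{(l)}=(v+t\gamma)\cdot\nu^{(l)}\quad(l<n),\qquad f_{(v,t)}^{(n)}=(v+t\gamma)\cdot\nu^{(n)}+(-1)^{n-1}t.
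\]
These $n+1$ linear forms in $(v,t)$ are independent, so this family is also cinematic. The same formulas give \eqref{osc} for $\Gamma_{(v,t)}=v+t\gamma$, $t>0$.

Theorem \ref{mainThm} therefore applies with $N=n+1$. By translation invariance and summation over unit cubes, it holds for measures on all of $\RR^n\times[1,2]$.

\begin{proof}[Proof of the estimate in Theorem \ref{wolffThm}]
Choose a measurable function $v'(v'',t)$ that attains half of the supremum in \eqref{defM}. Let $\mu$ be the image of Lebesgue measure under $(v'',t)\mapsto(v'(v'',t),v'',t)$. Then $\mu(B(u,r))\lesssim r^{n-1}$, and $\norm{M^\delta\phi}_p\lesssim\norm{A^{2\delta}\phi}_{L^p(\mu)}$. Apply Theorem \ref{mainThm} with $\alpha=n-1$.
\end{proof}

\begin{proof}[Proof of the estimate in Corollary \ref{fractalCor}]
Let $\phi=\sum_{k\geq0}\phi_k$ be a Littlewood--Paley decomposition, and let $p_0=(n-1)(n+1-\alpha)+1$. With $\omega_k(y)=2^{kn}(1+2^k|y|)^{-n-1}$, we have $|A\phi_k|\lesssim A^{2^{-k}}(|\phi|*\omega_k)$. Hence
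\[
\norm{A\phi_k}_{L^{p_0}(\mu)}\lesssim_\eps2^{\eps k}\norm\phi_{p_0}.
\]

Let $p_1=4n-2$. Ko, Lee and Oh \cite[Theorem 1.3]{KLO2} proved that $A$, multiplied by a smooth cutoff to $t\in(1/2,4)$, maps $L^{p_1}(\RR^n)$ to the Sobolev space $L^{p_1}_r(\RR^{n+1})$ for every $r<2/p_1$. The ball condition gives $L^{p_1}_r\subset L^{p_1}(\mu)$ for $r>(n+1-\alpha)/p_1$. Since $n+1-\alpha<2$, it follows that
\[
\norm{A\phi_k}_{L^{p_1}(\mu)}\lesssim2^{-ck}\norm\phi_{p_1}
\]
for some $c>0$. Interpolating these two bounds and the $L^\infty$ bound gives a summable estimate for $p_0<p<\infty$.
\end{proof}

\subsection{Sharpness}
Fix $\theta_0\in(0,1)$, and let $\delta=\rho^n$. Define
\[
R=\Big\{\sum_{k=1}^nc_k\gamma^{(k)}(\theta_0)\colon|c_k|\leq\rho^k\Big\},\qquad T=\{(v,t)\colon1\leq t\leq2,\ v+t\gamma(\theta_0)\in R\}.
\]
Let $\phi$ be a bump function equal to $1$ on a large constant dilate of $R$. Then $\norm\phi_p^p\sim|T|\sim\rho^{1+\dots+n}$, and the averages of $\phi$ are $\gtrsim\rho$ on $T$.

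The components of $\gamma'$ are linearly independent on every interval. We can therefore choose $\theta_0$ where the Wronskian of the last $n-2$ of them is nonzero. The projection of $T$ to the variables $(v'',t)$ then has measure $\gtrsim\rho^{1+\dots+(n-2)}$. Thus \eqref{wolffBound} forces $p\geq2n-1$.

For Corollary \ref{fractalCor}, choose $\theta_0$ with $\chi(\theta_0)>0$. The two shortest sides of $T$ have lengths comparable to $\rho^n$ and $\rho^{n-1}$. Consequently, for any ball $B$ of radius $r$,
\[
|T\cap B|\lesssim r^{n-1}\min\{r,\rho^{n-1}\}\rho^n\leq r^\alpha\rho^{p_0}.
\]
We may thus take $\mu$ to have density comparable to $\rho^{-p_0}$ on $T$. This forces $p\geq p_0$.

Finally, consider any osculating family, and let $\alpha=n-1$ and $c=N-\alpha$. Let $\Sigma\subset U$ be a small compact piece of an $(n-1)$--dimensional manifold on which $f_u(0),\dots,f_u^{(c-1)}(0)$ are constant. Derivatives of $f_u$ along $\Sigma$ are divisible by $\theta^c$, so the Wronskian of $n-1$ of them is $O(\theta^{(n-1)c})$. By \eqref{osc} and \eqref{gdot}, the Jacobian of $(u,\theta)\mapsto\Gamma_u(\theta)$ on $\Sigma\times[0,\rho]$ is $O(\rho^{(n-1)c})$.

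Take $\delta=\rho^{2(n-1)c}$, and linearize this map on cubes of side $\sqrt\delta$. We find that the $\delta$--neighborhood of its image has measure $O(\rho^{(n-1)c+1})$. If $\phi$ is the indicator of this neighborhood, then $A^\delta\phi\gtrsim\rho$ on $\Sigma$. Taking $\mu$ to be a multiple of surface measure on $\Sigma$, we see that \eqref{mainBound} requires $p\geq(n-1)c+1$.

\subsection{Proof of Theorem \ref{furstThm}}
Suppose the estimate fails for some $\eps>0$, along a sequence with $\delta,\eta\to0$. We may take $\delta$ dyadic, and replace $X$ and each $\Theta_u$ by maximal $\delta$--separated subsets. Choose $u\in X$ and then $\theta\in\Theta_u$ uniformly, and construct $F$ and $\sigma$ as in Section \ref{entSec}. The hypotheses give
\[
F(0,b\one)\geq tb,\qquad\sigma(x)=sx\qquad(0\leq b,x\leq1).
\]
The failure of the estimate gives $F(1,e_0)\leq s+b_*-\eps$.

Put $\beta_l=(b_*-ls)_+$. Then
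\[
|\beta|=\max_{1\leq j\leq N}\Big(jb_*-\frac{j(j-1)s}2\Big)\leq t.
\]
Lemma \ref{curveLem}(ii) gives $F(1,e_0)\geq s+b_*$, a contradiction.

For sharpness, let $f_u(\theta)=\sum_{l<N}u_l\theta^l$ and $\delta=L^{-K}$, where $K$ is a large fixed integer and $L\to\infty$. For $0\leq r\leq1$, let
\[
C_r=\Big\{\sum_{k=1}^Kc_kL^{-k}\colon c_k\in\mathbb Z,\ 0\leq c_k<L^r\Big\},
\]
and take $\Theta_u=C_s$. If $b_*=1$, then for any admissible $X$ the set in the theorem has covering number $O_K(\delta^{-s-1})$.

If $b_*<1$, then $|\beta|=t$, and we take $X=\prod_lC_{\beta_l}$. The hypotheses hold with $\eta=O(1/K)$. Each value $f_u(\theta)$ is within $O_K(\delta)$ of a sum $\sum_{k\leq K}c_kL^{-k}$ with integer coefficients $0\leq c_k\lesssim_KL^{b_*}$. The covering number is therefore $O_K(\delta^{-s-b_*})$.\qed

\appendix
\section{Exponents of partitions}
We record two standard pigeonholing facts. Each sequence of partitions below has at most $\delta^{-O(1)}$ cells.

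\begin{lem}\label{compareLem}
Suppose that each cell of $\cQ$ meets $O(\delta^{-t})$ cells of $\cP$. Then for every $\eps>0$, outside an event of probability $O(\delta^\eps)$,
\[
\delta^{t+\eps}\,\PP(\cQ(\omega))\leq\PP((\cP\vee\cQ)(\omega))\leq\PP(\cQ(\omega)).
\]
\end{lem}
\begin{proof}
Sum the probabilities of the cells that violate the first inequality.
\end{proof}

Taking $\cQ$ trivial shows that $\log_\delta\PP(\cP(\omega))$ is uniformly integrable. Thus if $\cP$ has exponent $e$, then $H(\cP)/\log(1/\delta)\to e$.

\begin{lem}\label{uniformLem}
Given countably many sequences of partitions, one can pass to a subsequence and condition on events of probability $\delta^{o(1)}$ so that all of them have exponents.
\end{lem}
\begin{proof}
Consider the first $K$ partitions. With probability tending to one, the vector of their values $\log_\delta\PP(\cP(\omega))$ lies in a fixed bounded subset of $\RR^K$. Hence it lies in a single cube of side $1/K$ on an event $\Omega$ of probability at least $c_K>0$.

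For every cell $Q$ we have $\PP(Q\mid\Omega)\leq c_K^{-1}\PP(Q)$. In each partition, the cells with $\PP(Q\mid\Omega)<\delta^{1/K}\PP(Q)$ have total conditional probability at most $\delta^{1/K}$. Let $K\to\infty$ sufficiently slowly as $\delta\to0$, and take a diagonal subsequence along which each coordinate of the centers of the cubes converges.
\end{proof}

\end{document}
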